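\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumerate,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\tr}[1]{{}^{\mathsf t}#1}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\newtheorem{situation}[definition]{Situation}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}

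\begin{document}
\title{Spherical functions of type N via Tate's functional equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the spherical functions and the unramified Plancherel measure of $\GL_n/\mathrm{O}_n$ for every $n$, over any non-archimedean local field of odd residue characteristic. More generally we treat the split symmetric space of every split reductive group. For simply laced groups we prove that the spherical function at the base point is a twisted square of the Chinta--Gunnells function, that is, of the unramified Whittaker value of the metaplectic double cover. This is the shape suggested by Jacquet's conjecture on orthogonal periods. As an application we obtain a closed formula for the Igusa zeta function of the principal minors of a symmetric matrix of any size.
\end{abstract}

\tableofcontents

\section{Introduction}

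Spherical functions on spaces of $p$-adic forms were introduced by Hironaka \cite{Hi88} and Hironaka--Sato \cite{HS} as generating functions for local densities. For alternating forms \cite{HS} and for unramified hermitian forms \cite{Hi99} they are given by Hall--Littlewood polynomials. For symmetric forms Hironaka found functional equations and computed the functions in size $2$. To the best of our knowledge, the problem of computing them in arbitrary size has remained open.

The difficulty is that $\GL_n/\mathrm{O}_n$ has spherical roots of type N. Such roots are excluded from the theory of dual groups of Sakellaridis--Venkatesh \cite{SV}, in which the unramified Plancherel density is a quotient of $L$-values. Jacquet \cite{Ja} conjectured that orthogonal periods are governed instead by Whittaker coefficients on the double cover of $\GL_n$. In agreement with this, Chinta--Offen \cite{CO12} expressed an orthogonal period of an Eisenstein series on $\GL_3$ through products of two quadratic multiple Dirichlet series.

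In this article we solve Hironaka's problem in odd residue characteristic, for all split symmetric spaces at once. We then prove that the answer factorises into two metaplectic pieces, in every rank.

\subsubsection*{Statement of the main results}

Let $F$ be a non-archimedean local field with ring of integers $\Oo$, uniformiser $\varpi$, residue field of odd order $q$, and Hilbert symbol $(\cdot,\cdot)$. Let $G$ be a pinned split reductive group over $\Oo$, with maximal torus $T$ of rank $r$ and Weyl group $W$. Put $K=G(\Oo)$. We write $g\mapsto\tr{g}$ for the Chevalley transposition and set
\[ g\cdot x=g\,x\,\tr{g},\qquad X=G(F)\cdot T(F). \]
For $G=\GL_n$ this is the set of invertible symmetric matrices. Almost every $x\in X$ is uniquely of the form $n\cdot d(x)$, with $n$ lower unipotent and $d(x)\in T(F)$. Let $\delta=\prod_{\alpha>0}|\alpha|$ and $\Lambda=T(F)/T(\Oo)^2$. The \emph{spherical function} of a character $\chi$ of $\Lambda$ is
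\[ \omega_\chi(x)=\int_K(\chi\delta^{-1/4})(d(k\cdot x))\,dk . \]
It is a Hecke eigenfunction with Satake parameter $\chi^2$, and $4^r$ characters share each parameter. For $\Phi\in C_c^\infty(X)^K$ we put $\widehat\Phi(\chi)=\int_X\Phi\,\omega_\chi\,dx$.

In the group algebra $\Cb[\Lambda]$ consider the elements
\[ z_\alpha=[\alpha^\vee(\varpi^2)],\qquad A=\prod_{\alpha>0}(1-z_\alpha),\qquad \Delta=\prod_{\alpha>0}(1-q^{-1}z_\alpha). \]
For a simple root $\alpha$ we define
\begin{equation}\label{introsigma}
\sigma_\alpha[t]=\frac{\gamma(\eta)}{\gamma(\mu)\gamma(\mu\eta)}\,[s_\alpha t],\qquad \eta=(\cdot,-\alpha(t)).
\end{equation}
Here $\gamma$ is Tate's gamma factor at $\frac12$, and the fraction is read as a rational function of $\chi$ through $\mu=\chi\circ\alpha^\vee$ (see Construction \ref{sigma}). We write $W(q^{-1})=\sum_wq^{-\ell(w)}$.

\begin{theorem}[Theorems \ref{CS} \& \ref{planch}]\label{intro1}
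The operators $\sigma_\alpha$ define an action of $W$. Every $K$-orbit in $X$ contains an element $t\in T(F)$ with $|\alpha(t)|\geq1$ for all $\alpha>0$, and for such $t$ we have
\[ \omega_\chi(t)=\frac{\delta^{-1/4}(t)}{W(q^{-1})}\;\chi\Big(\Delta\sum_{w\in W}\sigma_w\big(A^{-1}[t]\big)\Big). \]
If $d\chi$ is the Haar probability measure on the unitary characters of $\Lambda$, then
\[ \int_X|\Phi|^2dx=\frac{W(q^{-1})}{|W|}\int|\widehat\Phi(\chi)|^2\,\Big|\frac{\chi(A)}{\chi(\Delta)}\Big|^2d\chi\qquad\text{for all }\Phi\in C_c^\infty(X)^K . \]
\end{theorem}

Now let $G$ be simply laced. Chinta and Gunnells \cite{CG} attach to its root system a rational function $f(u)$, with one variable for each simple root, which we recall in Subsection \ref{recall}. It is the local factor of the quadratic Weyl group multiple Dirichlet series. By Chinta--Offen \cite{CO13} and McNamara \cite{Mc} it gives, up to normalisation, the values at the identity of the spherical Whittaker functions on the double cover. In Construction \ref{star} we define a product $\star$, which is multiplication of monomials twisted by explicit Hilbert symbols. Our main result is the following.

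\begin{theorem}[Theorem \ref{factor} \& Corollary \ref{density}]\label{intro2}
Let $G$ be simply laced and let $\Phi$ be a $K$-invariant function supported on $X\cap K$. With $\star$ formed from the restriction of $\Phi$ to $T(\Oo)$, we have
\[ \widehat\Phi(\chi)=\chi\big(\Delta\cdot(f\star f)\big). \]
For $G=\GL_n$ the spectral measure of $1_{X\cap K}$, on the torus of unitary Satake parameters $z$, is
\[ \frac{2^n\,W(q^{-1})}{n!}\;\|f\|_z^4\;|A(z)|^2\,dz, \]
where $\|f\|^2_z$ is the mean of $|f(u)|^2$ over the square roots $u$ of $z$.
\end{theorem}

Thus for $\GL_n/\mathrm{O}_n$ the place of the $L$-value is taken by the \emph{square} of the metaplectic Whittaker density $\|f\|_z^2$.

The same method computes the local zeta function of the prehomogeneous space of symmetric matrices under a Borel subgroup, whose zeta functions go back to Shintani \cite{Sh} for $n=2$ and to Sato \cite{Sato}. Let $d_i(x)$ be the $i$-th leading principal minor. Let $f_m$ and $\Delta_m$ be the functions $f$ and $\Delta$ for the root system $A_m$, with $z=u^2$. We write $f_m^{\rm ev}$ for the part of $f_m$ which is even in each of $u_{m-1},u_{m-3},\dots$.

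\begin{theorem}[Theorem \ref{minors}]\label{intro3}
For every $n\geq 1$, with $u_i=q^{-1/2-s_i}$, we have
\[ \int_{\Sym_n(\Oo)}\prod_{i=1}^n|d_i(x)|^{s_i}\,dx=(1-q^{-1})^n\,\Delta_{n-1}(u)\,f_n^{\rm ev}(u_1,\dots,u_n)\,f_{n-1}^{\rm ev}(u_1,\dots,u_{n-1}). \]
\end{theorem}

\subsubsection*{Structure of the proof}

The function $\chi\mapsto\omega_\chi(x)$ is the Fourier transform of the push-forward along $d$ of the invariant measure on $K\cdot x$. In Section \ref{prelim} we note that for a suitable Iwahori orbit this push-forward is a point mass on $\Lambda$. In Section \ref{action} we enlarge the orbit one simple root at a time. After integration along the fibres of a parabolic, each step is a question about binary quadratic forms, which is answered by Tate's functional equation. This gives \eqref{introsigma}, and Theorem \ref{intro1} follows in Section \ref{formula}.

The two gamma factors in the denominator of \eqref{introsigma} come from two actions of $F^\times$ on $\Cb[\Lambda]$: translation along $\alpha^\vee$, and its twist by $\eta$. The main point, in Section \ref{fact}, is that a two-colouring of the Dynkin diagram sorts these actions into two families which commute with each other. Each family satisfies the commutation relations of the metaplectic torus, and $\sigma_\alpha$ becomes the tensor square of the Chinta--Gunnells operator. A uniqueness lemma for $W$-invariant elements then gives Theorems \ref{intro2} and \ref{intro3}.

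Let us indicate what is due to others. Casselman's method \cite{Ca} was extended to homogeneous spaces by Hironaka \cite{Hi99,Hi10} and Sakellaridis \cite{Sak}. They show that spherical functions are sums over a Weyl group, whose coefficients are determined by functional equations in rank one. The formula of Theorem \ref{intro1} has this general form, and its content is the explicit action. The recursion along simple roots is modelled on the one for Iwahori--Whittaker functions in \cite{PP}, and the proof of the Plancherel formula is Macdonald's orthogonality argument. Lemma \ref{unique} is a variant of an argument in \cite{CFG}. Related results on symmetric matrices are the formula for local densities of Sato--Hironaka \cite{SH}, the freeness of $C_c^\infty(X)^K$ over the Hecke algebra due to Corato-Zanarella \cite{CZ}, and Do's fundamental lemma for Kloosterman integrals \cite{Do}. We do not use them. We do not treat residue characteristic $2$, nor other spherical varieties with roots of type N.

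\section{Preliminaries on split symmetric spaces}\label{prelim}

In this section we fix notation and locate the orbits of $K$ relative to the big cell.

\subsection{The big cell}

\begin{situation}
\begin{enumerate}[(a)]
\item We write $Y=X_*(T)$, and $\Pi$ for the set of simple roots. For $\alpha\in\Pi$ the pinning gives $\varphi_\alpha\colon\SL_2\to G$. The transposition is the anti-involution which fixes $T$ and satisfies $\tr{\varphi_\alpha(g)}=\varphi_\alpha(\tr{g})$.
\item Let $N$ be the positive maximal unipotent subgroup and $U=\tr{N}$. Let $I=U(\Oo)T(\Oo)N(\varpi\Oo)$.
\item The \emph{degree} $\nu(t)\in Y$ of $t\in T(F)$ is defined by $\langle\omega,\nu(t)\rangle=\ord\omega(t)$. The set of $t$ with antidominant degree is $T^-$.
\item We write $\nu\geq\nu'$ if $\langle\omega,\nu-\nu'\rangle\geq0$ for all dominant weights $\omega$. The word \emph{lowest} refers to a fixed translation-invariant total order on $Y$ refining $\geq$.
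\end{enumerate}
\end{situation}

Since $2$ is invertible, the $G(F)$-orbits in $X$ are open and closed. The map $(n,t)\mapsto n\cdot t$ identifies $U(F)\times T(F)$ with $X\cap UTN$, whose complement has measure zero. The square of the canonical bundle of the variety $G\cdot1$ has a $G$-invariant generator, and hence $X$ has an invariant measure $dx$. Invariance of this generator under $TU$ shows that we may normalise it by
\[ dx=\delta^{1/2}(t)\,dn\,dt,\qquad \vol U(\Oo)=\vol T(\Oo)^2=1 . \]

\begin{proposition}[Delorme--S\'echerre]\label{cartan}
We have $X=K\cdot T^-$.
\end{proposition}

\begin{proof}
Let $t\in T(F)$. Its stabiliser $H$ is the fixed group of the involution $\theta(g)=t\,\tr{g}^{-1}t^{-1}$, which inverts $T$. As $G$ is split and $q$ is odd, the main theorem of \cite{DS} gives $G(F)=\bigcup_yH(F)\,y\,T(F)K$, where $y$ runs through elements of $G(F)$ such that $\theta$ inverts $yTy^{-1}$. For such $y$ the element $y^{-1}\theta(y)$ centralises $T$, so $y^{-1}\cdot t\in T(F)$. Hence $G(F)\cdot t\subset K\cdot T(F)$. Finally $W$ has representatives $k\in K$ with $\tr{k}=k^{-1}$.
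\end{proof}

\begin{lemma}\label{position}
Let $t\in T^-$ and let $x=n\cdot t'$ lie in the double coset $KtK$, with $n\in U(F)$ and $t'\in T(F)$.
\begin{enumerate}[(a)]
\item We have $\nu(t')\geq\nu(t)$. In case of equality $n\in U(\Oo)$.
\item If $x\in K\cdot t$ and $\nu(t')=\nu(t)$ is regular, then $t'\in tT(\Oo)^2$.
\item We have $I\cdot t\subset U(F)\cdot tT(\Oo)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be the highest vector of the Weyl module over $\Oo$ of a dominant weight $\omega$. The operator norm of $x$ on this module is $|\omega(t)|$. We have $xv=\omega(t')\,nv$ and $\|nv\|\geq1$, which gives the inequality in (a). In case of equality $\|nv\|=1$ for all $\omega$. The Iwasawa decomposition then gives $n\in KN(F)\cap U(F)=U(\Oo)$.

For (b) write $x=k\cdot t$ and use the contravariant form with $\langle v,v\rangle=1$. If $a\in\Oo$ is the coefficient of $v$ in $\tr{k}v$, then regularity gives
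\[ \omega(t')=\langle t\,\tr{k}v,\tr{k}v\rangle\in\omega(t)(a^2+\varpi\Oo). \]
So the unit $\omega(t'/t)$ is a square for every dominant $\omega$.

For (c) it suffices to consider $m\cdot t=m\,(t\,\tr{m}\,t^{-1})\,t$ with $m\in N(\varpi\Oo)$. The bracket lies in $U(\varpi\Oo)$. By the Iwahori factorisation $d(m\cdot t)\in tT(1+\varpi\Oo)\subset tT(\Oo)^2$.
\end{proof}

\subsection{The Satake transform}

\begin{construction}
For $\Phi\in C_c^\infty(X)^I$ we define the formal sum
\[ S\Phi=\sum_{t\in\Lambda}S\Phi(t)\,[t],\qquad S\Phi(t)=\delta^{1/4}(t)\int_{U(F)}\Phi(n\cdot t)\,dn . \]
The integral converges because unipotent orbits are closed. By Lemma \ref{position}(a) the degrees occurring in $S\Phi$ lie in finitely many translates of the cone $\{\nu\geq0\}$. On such sums $\Delta$ is invertible, and we put
\[ Z\Phi=\Delta^{-1}S\Phi . \]
Whenever one side converges absolutely we have $\chi(S\Phi)=\int_X\Phi(x)(\chi\delta^{-1/4})(d(x))\,dx$. If $\Phi$ is $K$-invariant, this is $\widehat\Phi(\chi)$.
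\end{construction}

Lemma \ref{position} translates into the following statement.

\begin{corollary}\label{triangular}
Let $t\in T^-$ and $\Phi=1_{K\cdot t}$.
\begin{enumerate}[(a)]
\item We have $S1_{I\cdot t}=\vol(I\cdot t)\,\delta^{-1/4}(t)\,[t]$.
\item The sums $S\Phi$, $Z\Phi$ and $A\,Z\Phi$ are supported in degrees $\geq\nu(t)$. In degree $\nu(t)$ each of them equals $\delta^{1/4}(t)\sum_{\nu(t')=\nu(t)}\Phi(t')[t']$. If $\nu(t)$ is regular, this is $\delta^{1/4}(t)[t]$.
\end{enumerate}
\end{corollary}

\section{Tate's functional equation and a Weyl group action}\label{action}

In this section we compute the effect on $S\Phi$ of averaging over a minimal parahoric subgroup. The main result is Proposition \ref{recursion}.

\subsection{Binary quadratic forms}

Let $\Gamma=F^\times/\Oo^{\times2}$. A character $\mu$ of $\Gamma$ is determined by $u=\mu(\varpi)$ and by whether or not it is ramified. We put $z=u^2$. The rational functions of $\mu$ form the ring $\mathcal K=\Cb(z)\otimes_{\Cb[z^{\pm1}]}\Cb[\Gamma]\cong\Cb(u)\times\Cb(u)$.

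Fix an additive character $\psi$ of conductor $\Oo$. Let $\iota=(\varpi,\varpi)=(\varpi,-1)$, and let $g=q^{-1/2}\sum_{a}(a,\varpi)\psi(a/\varpi)$ be the normalised quadratic Gauss sum, so that $g^2=\iota$. Tate's factor $\gamma(\mu)=\gamma(\frac12,\mu,\psi)$ is
\begin{equation}\label{gamma}
\gamma(\mu)=\frac{1-q^{-1/2}u}{1-q^{-1/2}u^{-1}}\quad(\mu\text{ unramified}),\qquad\gamma(\mu)=gu\quad(\mu\text{ ramified}).
\end{equation}
For $D\in F^\times$ we put $\eta_D=(\cdot,-D)$ and $\gamma_D(\mu)=\gamma(\mu)\gamma(\mu\eta_D)/\gamma(\eta_D)$. For $p\in\mathcal K$ we define
\begin{equation}\label{flip}
p^{D}(\mu)=\mu(D)\,\gamma_D(\mu)^{-1}\,p(\mu^{-1}).
\end{equation}

Let $Q$ be a symmetric $2\times2$ matrix of determinant $D$, viewed as a quadratic form. For $\phi\in C_c^\infty(F^2)$ put
\[ \zeta_\phi(\mu)=\int_{F^2}\phi(v)\,\mu(Q(v))\,|Q(v)|^{-1/2}dv,\qquad\widehat\phi(v)=\int_{F^2}\phi(w)\,\psi(\det(v,w))\,dw . \]

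\begin{lemma}\label{tate}
We have $(1-q^{-1}z)^2\zeta_\phi\in\Cb[\Gamma]$ and $(\zeta_{\widehat\phi})^D=\zeta_\phi$.
\end{lemma}

\begin{proof}
The Fourier transform commutes with $\SL_2(F)$, so we may take $Q$ diagonal. Replacing $Q$ by $cQ$ multiplies $\zeta_\phi(\mu)$ by $\mu(c)|c|^{-1/2}$ and $D$ by $c^2$, which preserves the assertion. So we may assume that $Q=a^2+Db^2$. This is the norm form $\mathrm N$ of $E=F[\theta]/(\theta^2+D)$, and $\det(v,w)=\mathrm{Tr}(\bar vw/2\theta)$.

Now $\zeta_\phi$ is Tate's integral \cite{Ta} for the character $\mu\circ\mathrm N$ at $s=\frac12$. It is a Laurent polynomial times $L(\frac12,\mu)L(\frac12,\mu\eta_D)$, which gives the first claim. The local functional equation says that $\zeta_{\widehat\phi}(\mu^{-1})$ is $\zeta_\phi(\mu)$ times
\[ \mu\big(\mathrm N(1/2\theta)\big)\,\gamma(\tfrac12,\mu\circ\mathrm N,\psi\circ\mathrm{Tr})=\mu(D)^{-1}\gamma_D(\mu). \]
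Here we used $\mu(4)=1$ and the inductivity of gamma factors, with Langlands constant $\gamma(\eta_D)$.
\end{proof}

Let $a_Q(\mu)$ be the mean of $\mu(Q(v))|Q(v)|^{-1/2}$ over the primitive vectors $v\in\Oo^2$. Let $b_Q(\mu)$ be its mean over $\Oo^\times\times\varpi\Oo$.

\begin{lemma}\label{rankone}
We have $(1-q^{-1}z)\,a_Q\in\Cb[\Gamma]$ and
\[ a_Q=\frac{1-q^{-1}z}{1+q^{-1}}\cdot\frac{b_Q-z\,b_Q^{D}}{1-z}. \]
\end{lemma}

\begin{proof}
Let $\zeta_0$ and $\zeta_1$ be the zeta integrals of the indicator functions of $L_0=\Oo^2$ and $L_1=\Oo\times\varpi\Oo$. Scaling a lattice by $\varpi$ multiplies its zeta integral by $q^{-1}z$. Hence
\[ a_Q=\frac{(1-q^{-1}z)\,\zeta_0}{1-q^{-2}},\qquad b_Q=\frac{q\zeta_1-z\zeta_0}{1-q^{-1}}. \]
The Fourier transforms of $1_{L_0}$ and $1_{L_1}$ are $1_{L_0}$ and $q^{-1}1_{\varpi^{-1}L_1}$. Lemma \ref{tate} gives $\zeta_0^D=\zeta_0$ and $z\zeta_1^D=\zeta_1$. Therefore $zb_Q^D=(q\zeta_1-\zeta_0)/(1-q^{-1})$, and $b_Q-zb_Q^D=(1-z)\zeta_0/(1-q^{-1})$.
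\end{proof}

\subsection{Integration along a parabolic subgroup}

\begin{construction}\label{sigma}
Let $R\subset\Cb[\Lambda]$ be spanned by the elements $z^\lambda=[\varpi^{2\lambda}]$ with $\lambda\in Y$. Then $\Vc=\Frac(R)\otimes_R\Cb[\Lambda]$ has dimension $4^r$ over $\Frac(R)$. For $\alpha\in\Pi$ the group $\Gamma$ acts on $\Vc$ by $\tau_\alpha(c)[t]=[t\alpha^\vee(c)]$, and this extends to an action of $\mathcal K$. We define
\[ \sigma_\alpha[t]=\tau_\alpha\big(\gamma_{\alpha(t)}^{-1}\big)[s_\alpha t]. \]
Since $\gamma_D$ only depends on the square class of $D$, we have $\sigma_\alpha z^\lambda=z^{s_\alpha\lambda}\sigma_\alpha$. So $\sigma_\alpha$ extends to an $s_\alpha$-semilinear operator on $\Vc$. We also put
\[ D_\alpha=(1+\sigma_\alpha)\circ(1-z_\alpha)^{-1}=(1-z_\alpha)^{-1}(1-z_\alpha\sigma_\alpha). \]

A coset of $\alpha^\vee(F^\times)$ in $\Lambda$ is called an \emph{$\alpha$-string}. The square class of $\alpha(t)$ is constant on each string, and $s_\alpha t=t\alpha^\vee(D)$ with $D=\alpha(t)^{-1}$. Thus $\sigma_\alpha$ preserves strings, and
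\begin{equation}\label{string}
\sigma_\alpha\big(\tau_\alpha(p)[t]\big)=\tau_\alpha(p^{D})[t]\qquad(p\in\mathcal K).
\end{equation}
From \eqref{gamma} we get $\gamma_D(\mu)\gamma_D(\mu^{-1})=1$, so $\sigma_\alpha^2=1$.
\end{construction}

Let $\mathcal M$ be the space of $\Phi\in C_c^\infty(X)^I$ for which $\Delta S\Phi$ is a finite sum. For $\Phi\in\mathcal M$ we regard $S\Phi$ as an element of $\Vc$. Let $e_\alpha$ denote averaging over the parahoric subgroup $\varphi_\alpha(\SL_2(\Oo))I$.

\begin{proposition}\label{recursion}
For $\Phi\in\mathcal M$ we have $e_\alpha\Phi\in\mathcal M$ and
\begin{equation}\label{rec}
S(e_\alpha\Phi)=\frac{1-q^{-1}z_\alpha}{1+q^{-1}}\,D_\alpha(S\Phi).
\end{equation}
\end{proposition}

\begin{proof}
We first work on the string through a fixed $t\in T(F)$. Put $D=\alpha(t)^{-1}$. For a symmetric matrix $Q$ of determinant $D$ let
\[ y(Q)=\varphi_\alpha\big(Q\,\diag(1,\alpha(t))\big)\,t . \]
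Then $y(kQ\,\tr{k})=\varphi_\alpha(k)\cdot y(Q)$ for $k\in\SL_2(F)$, and $y(\diag(c,D/c))=t\alpha^\vee(c)$. Let $U_\alpha\subset U$ be the unipotent radical of the parabolic subgroup attached to $\alpha$, and put
\[ \phi(Q)=\delta^{1/4}(t)\int_{U_\alpha(F)}\Phi(n\cdot y(Q))\,dn . \]
The set $U_\alpha\,\varphi_\alpha(\SL_2)\,t\,\tr{U_\alpha}$ is closed in the open Bruhat cell of the parabolic. The matrix coefficient whose non-vanishing defines this cell is constant on the set, so the set is closed in $G$. Hence $\phi$ is locally constant with compact support. It is invariant under the group $I_2$ of matrices in $\SL_2(\Oo)$ with upper right entry in $\varpi\Oo$.

In the coordinates $Q_{11}=c$ and $Q_{12}=bc$ the $\SL_2(F)$-invariant measure is $dQ=|c|\,db\,d^\times c$. Moreover $\delta^{1/4}(\alpha^\vee(c))=|c|^{1/2}$. For $|u|$ small we obtain
\[ \sum_{c\in\Gamma}S\Phi(t\alpha^\vee(c))\,\mu(c)=\int\phi(Q)\,\mu(Q_{11})|Q_{11}|^{-1/2}\,dQ=\int\phi(Q)\,b_Q(\mu)\,dQ, \]
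where the second equality follows by averaging over $I_2$. Replacing $\Phi$ by $e_\alpha\Phi$ replaces $\phi$ by its average over $\SL_2(\Oo)$, and hence $b_Q$ by $a_Q$. Both integrals are finite sums, because the $I_2$-orbits are open. By Lemma \ref{rankone} and \eqref{string}, the sums $S\Phi$ and $S(e_\alpha\Phi)$ are rational on each string, and \eqref{rec} holds string by string. Furthermore $(1-q^{-1}z_\alpha)S(e_\alpha\Phi)$ is finite on each string.

The polynomial $\Delta'=\Delta/(1-q^{-1}z_\alpha)$ is $s_\alpha$-invariant, so it commutes with the stringwise operator $D_\alpha$. By assumption $\Delta'S\Phi$ is supported on finitely many strings. Hence so is $\Delta'S(e_\alpha\Phi)$. It follows that $\Delta S(e_\alpha\Phi)$ is a finite sum, and that \eqref{rec} holds in $\Vc$.
\end{proof}

\subsection{The braid relations}

\begin{corollary}\label{invariance}
For $\Phi\in C_c^\infty(X)^K$ the element $Z\Phi$ lies in $\Delta^{-2}\Cb[\Lambda]$ and is fixed by every $\sigma_\alpha$. The $\sigma_\alpha$ extend to a semilinear action $w\mapsto\sigma_w$ of $W$ on $\Vc$.
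\end{corollary}

\begin{proof}
The $e_\alpha$ generate the Hecke algebra of $(K,I)$, which contains the average $e_K$ over $K$. For $t\in T^-$ we have $1_{I\cdot t}\in\mathcal M$ by Corollary \ref{triangular}(a), and therefore $1_{K\cdot t}\in\mathcal M$. By Proposition \ref{cartan} these functions span $C_c^\infty(X)^K$. If $e_\alpha\Phi=\Phi$, then \eqref{rec} shows that $\sigma_\alpha$ fixes $(1-q^{-1}z_\alpha)^{-1}S\Phi$, and hence $Z\Phi$.

Choose representatives $t_1,\dots,t_{4^r}\in T^-$ of $\Lambda/\varpi^{2Y}$ with regular degrees, and put $Z_i=Z1_{K\cdot t_i}$. By Corollary \ref{triangular}(b), for $0\neq h\in R$ the lowest term of $hZ_i$ is a multiple of some $z^\lambda[t_i]$. Such terms cannot cancel for different $i$. So the $Z_i$ form a basis of $\Vc$. A word in the $\sigma_\alpha$ which is trivial in $W$ is $\Frac(R)$-linear and fixes this basis, so it is the identity.
\end{proof}

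\section{The explicit formula and the Plancherel measure}\label{formula}

We can now prove Theorem \ref{intro1}. Consider the operator $\mathcal D=\sum_{w\in W}\sigma_w\circ A^{-1}$ on $\Vc$.

\begin{theorem}\label{CS}
For $t\in T^-$ we have
\begin{equation}\label{CSeq}
Z1_{K\cdot t}=\frac{\vol(K\cdot t)\,\delta^{-1/4}(t)}{W(q^{-1})}\,\mathcal D[t].
\end{equation}
The integral $\omega_\chi(t)$ converges absolutely if $|\chi(z_\alpha)|<q$ for all $\alpha>0$. As a rational function of $\chi$ it equals $\delta^{-1/4}(t)\,W(q^{-1})^{-1}\,\chi(\Delta\,\mathcal D[t])$.
\end{theorem}

\begin{proof}
Since $A/(1-z_\alpha)$ is $s_\alpha$-invariant, $\mathcal D$ has $D_\alpha$ as a right factor. If $\sigma_\alpha h=h$, then
\[ D_\alpha\big((1-q^{-1}z_\alpha)h\big)=(1+q^{-1})h . \]
Together with \eqref{rec} this gives $\mathcal DS(e_\alpha\Phi)=\mathcal DS\Phi$ for all $\Phi\in\mathcal M$. The trivial character of the Hecke algebra of $(K,I)$ sends $e_K$ and all $e_\alpha$ to $1$. Hence
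\[ \mathcal DS\Phi=\mathcal DS(e_K\Phi)=Z(e_K\Phi)\sum_{w\in W}w(\Delta/A)=W(q^{-1})\,Z(e_K\Phi). \]
The second equality is the invariance of $Z(e_K\Phi)$, and the third is Macdonald's identity \cite{Ma}. Taking $\Phi=1_{I\cdot t}$ gives \eqref{CSeq}.

The series $S1_{K\cdot t}$ has non-negative coefficients and lies in $\Delta^{-1}\Cb[\Lambda]$. So it converges absolutely in the stated region, where its value is $\vol(K\cdot t)\,\omega_\chi(t)$.
\end{proof}

Let $\langle\cdot,\cdot\rangle$ be the inner product of $\ell^2(\Lambda)$, which we identify with the $L^2$-space of the unitary dual of $\Lambda$.

\begin{theorem}\label{planch}
For $\Phi,\Phi'\in C_c^\infty(X)^K$ we have
\[ \int_X\Phi\,\overline{\Phi'}\,dx=\frac{W(q^{-1})}{|W|}\,\langle A\,Z\Phi,\;A\,Z\Phi'\rangle . \]
\end{theorem}

\begin{proof}
Consider the elements of $\Vc$ whose denominator is a product of factors $1-q^{-1}z_\beta$, for arbitrary roots $\beta$. They form a $W$-stable subspace of $\ell^2(\Lambda)$. On this subspace $W$ acts by isometries, since $|\gamma_D(\mu)|=1$ for unitary $\mu$. The quotient $A/wA$ is a monomial up to sign. For $W$-invariant $Z$ we therefore have
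\[ \langle AZ,\,A\,\mathcal D[t]\rangle=\sum_w\langle (wA)Z,\,\sigma_w[t]\rangle=|W|\,\langle AZ,[t]\rangle . \]
Take $\Phi=1_{K\cdot t'}$ and $\Phi'=1_{K\cdot t}$ with $t,t'\in T^-$. By \eqref{CSeq} the right hand side of the theorem is
\[ \vol(K\cdot t)\,\delta^{-1/4}(t)\,\langle A\,Z\Phi,[t]\rangle . \]
By Corollary \ref{triangular}(b) this vanishes unless $\nu(t)\geq\nu(t')$. By hermitian symmetry it vanishes unless $\nu(t)=\nu(t')$, and so does the left hand side. If the degrees agree, it equals $\vol(K\cdot t)\,\Phi(t)$, as required.
\end{proof}

\section{The proof of the factorisation}\label{fact}

In this section we prove Theorems \ref{intro2} and \ref{intro3}. We assume that $G$ is simply laced.

\subsection{Recollection on the Chinta--Gunnells function}\label{recall}

For $\kappa=\sum\kappa_\alpha\alpha^\vee$ in the coroot lattice $Q^\vee$ we write $u^\kappa=\prod_{\alpha\in\Pi}u_\alpha^{\kappa_\alpha}$. We regard $A$ and $\Delta$ as polynomials in $u$ by means of $z^\kappa=u^{2\kappa}$. Put
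\[ j_m(x)=\frac{1-q^{-1/2}x^{-1}}{1-q^{-1/2}x}\,x^{-m}\quad(m\text{ even}),\qquad j_m(x)=x^{-m-1}\quad(m\text{ odd}). \]
The formula $\rho_\alpha u^\kappa=j_{\langle\alpha,\kappa\rangle}(u_\alpha)\,u^\kappa$ defines an operator on $\Cb(u)$ which is $s_\alpha$-semilinear over $\Cb(z)$. The following result is in \cite[Section 3]{CG} and \cite{CFG}, where the variables are $x_\alpha=q^{-1/2}u_\alpha$.

\begin{theorem}[Chinta--Gunnells, Chinta--Friedberg--Gunnells]\label{CGthm}
The $\rho_\alpha$ define an action of $W$. The invariant function $f=\sum_w\rho_w(A^{-1})$ has the property that $\Delta f$ is a polynomial with constant term $1$.
\end{theorem}

For example, in the variables $x_i=q^{-1/2}u_i$ one has
\begin{equation}\label{f12}
f_1=\frac1{1-x_1},\qquad f_2=\frac{1-x_1x_2}{(1-x_1)(1-x_2)(1-qx_1^2x_2^2)}.
\end{equation}

\subsection{Two commuting metaplectic tori}

Besides $\tau_\alpha$ there is a second action of $\Gamma$ on $\Vc$, given by
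\[ \tau'_\alpha(c)[t]=(c,-\alpha(t))\,[t\alpha^\vee(c)]. \]
Note that $\tau_\alpha(\varpi)^2=\tau'_\alpha(\varpi)^2=z_\alpha$. The next lemma shows that all Gauss sums disappear when $\sigma_\alpha$ is written in terms of both actions.

\begin{lemma}\label{key}
Let $h\in\Cb[\Lambda]$ be homogeneous of degree $\nu$. Let $m,m'$ be integers with $m+m'=\langle\alpha,\nu\rangle$, and assume that $\tau_\alpha(a)h=(a,\varpi)^mh$ for all $a\in\Oo^\times$. Then
\[ \sigma_\alpha h=j_m(x)\,j_{m'}(y)\,h,\qquad\text{where }x=\tau_\alpha(\varpi),\ y=\tau'_\alpha(\varpi). \]
\end{lemma}

\begin{proof}
We may assume that $h$ is supported on elements $t$ with $\alpha(t)\in a\varpi^{m+m'}\Oo^{\times2}$, for a fixed unit $a$. Put $e=(a,\varpi)$ and $\eta=(\cdot,-a\varpi^{m+m'})$. On the $\Gamma$-translates of $h$ we have $y=\eta(\varpi)x$, with $\eta(\varpi)=\iota^{1+m+m'}e$. Hence
\[ s_\alpha h=\tau_\alpha(a\varpi^{m+m'})^{-1}h=e^mx^{-m-m'}h=e^{m+m'}\iota^{mm'}\,x^{-m}y^{-m'}h . \]
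On these translates $\mu$ is ramified exactly if $m$ is odd, and $\mu\eta$ is ramified exactly if $m'$ is odd. Their values at $\varpi$ are $x$ and $y$. By \eqref{gamma} we get $\sigma_\alpha h=C\,j_m(x)j_{m'}(y)h$, where
\[ C=e^{m+m'}\iota^{mm'}\,\gamma(\eta)\,g^{-c} \]
and $c$ is the number of odd integers among $m,m'$. If $c=0$, every factor is $1$. If $c=1$, then $\gamma(\eta)=ge$ and $C=1$. If $c=2$, then $\gamma(\eta)=1$ and $C=\iota g^{-2}=1$.
\end{proof}

\begin{construction}\label{star}
The Cartan matrix and the Hilbert symbol are symmetric. So the $\tau'_\alpha(c)$ commute among themselves, as do the $\tau_\alpha(c)$, while
\[ \tau'_\beta(c')\,\tau_\alpha(c)=(c,c')^{\langle\beta,\alpha^\vee\rangle}\,\tau_\alpha(c)\,\tau'_\beta(c'). \]
Choose a partition $\Pi=\Pi_+\sqcup\Pi_-$ such that adjacent roots lie in different parts, and write $\kappa=\kappa_++\kappa_-$ accordingly. Put
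\[ (L_\alpha,R_\alpha)=(\tau_\alpha,\tau'_\alpha)\ \text{ for }\alpha\in\Pi_+,\qquad(L_\alpha,R_\alpha)=(\tau'_\alpha,\tau_\alpha)\ \text{ for }\alpha\in\Pi_- . \]
Then every $L_\alpha(c)$ commutes with every $R_\beta(c')$. The commutator of $L_\alpha(c)$ and $L_\beta(c')$ is $(c,c')^{\langle\beta,\alpha^\vee\rangle}$, and the same holds for the family $R_\alpha$.

Write $\tau^\kappa=\prod\tau_\alpha(\varpi)^{\kappa_\alpha}$, and define $\tau'^{\,\kappa}$ in the same way. Put $L^\kappa=\tau^{\kappa_+}\tau'^{\,\kappa_-}$ and $R^\kappa=\tau^{\kappa_-}\tau'^{\,\kappa_+}$. Let $\xi=\sum\xi(t)[t]$ be an element of degree $0$ which is fixed by all $\tau_\alpha(\Oo^\times)$. We define
\[ u^\kappa\star u^{\kappa'}=L^\kappa R^{\kappa'}\xi . \]
This extends to a $\Cb(z)$-bilinear map $\Cb(u)\times\Cb(u)\to\Vc$. To make it explicit, put $\lambda=\kappa_-+\kappa'_+$ and $\lambda^\sharp=\sum\lambda_\alpha\alpha$. Then $L^\kappa R^{\kappa'}=\tau^{\kappa+\kappa'-\lambda}\tau'^{\,\lambda}$, and applying the factors of $\tau'^{\,\lambda}$ one at a time gives
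\begin{equation}\label{explicit}
u^\kappa\star u^{\kappa'}=\iota^{\langle\lambda^\sharp,\lambda\rangle/2}\sum_{t\in T(\Oo)/T(\Oo)^2}\xi(t)\,(\lambda^\sharp(t),\varpi)\,[t\varpi^{\kappa+\kappa'}].
\end{equation}
\end{construction}

\begin{proposition}\label{square}
For $h,h'\in\Cb(u)$ we have $\sigma_\alpha(h\star h')=\rho_\alpha h\star\rho_\alpha h'$.
\end{proposition}

\begin{proof}
By semilinearity we may take $h=u^\kappa$ and $h'=u^{\kappa'}$. Put $m=\langle\alpha,\kappa\rangle$ and $m'=\langle\alpha,\kappa'\rangle$. Let $a$ be a unit. The Hilbert symbol of two units is trivial, so $L_\alpha(a)$ and $R_\alpha(a)$ fix $\xi$. Hence they act on $h\star h'$ by $(a,\varpi)^m$ and $(a,\varpi)^{m'}$. We apply Lemma \ref{key}, with $m$ and $m'$ exchanged if $\alpha\in\Pi_-$, and find
\[ \sigma_\alpha(h\star h')=j_m(L_\alpha(\varpi))L^\kappa\;j_{m'}(R_\alpha(\varpi))R^{\kappa'}\,\xi . \]
The commutation relations give $L_\alpha(\varpi)^kL^\kappa=L^{\kappa+k\alpha^\vee}$ whenever $km$ is even. This covers every power which occurs, because $j_m$ is an even function for odd $m$. The same applies to $R_\alpha$.
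\end{proof}

\subsection{Lowest terms of invariant elements}

\begin{lemma}\label{unique}
Let $0\neq H\in\Delta^{-2}\Cb[\Lambda]$ be $W$-invariant, and let $H_\nu$ be its lowest homogeneous part. Then $\nu$ is antidominant. If $\langle\alpha,\nu\rangle=0$ for some $\alpha\in\Pi$, then $\tau_\alpha(\Oo^\times)$ fixes $H_\nu$.
\end{lemma}

\begin{proof}
The finite sum $P=\Delta^2H$ has the same lowest part, and $P=(\Delta/s_\alpha\Delta)^2\sigma_\alpha P$. Let $t$ occur in $H_\nu$, and put $D=\alpha(t)^{-1}$ and $m=\langle\alpha,\nu\rangle$. Put $p(\mu)=\sum_{c\in\Gamma}P(t\alpha^\vee(c))\mu(c)$. On each of the two components of the character group of $\Gamma$ this is a polynomial in $u$, and on at least one of them its constant term is non-zero. We work on such a component. By \eqref{string} we have
\[ p(\mu)=\gamma(\eta_D)\,k(\mu)\,k(\mu\eta_D)\,\mu(D)\,p(\mu^{-1}),\qquad k(\mu)=\frac{1-q^{-1}z}{1-q^{-1}z^{-1}}\,\gamma(\mu)^{-1}. \]
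By \eqref{gamma} the function $k$ has a simple zero at $u=0$. Comparing orders at $u=0$ gives $\deg p=2-m$.

On the circle $|u|=q^{1/2}$ the function $k(\mu)$ has no pole. It has one zero there if $\mu$ is unramified, and two if $\mu$ is ramified. Hence $\deg p\geq2+c$, where $c$ is the number of ramified characters among $\mu$ and $\mu\eta_D$. This shows $m\leq-c\leq0$. If $m=0$, then $\mu$ must be unramified. So the constant term of $p$ vanishes on the ramified component, which is the second assertion.
\end{proof}

\subsection{The base point}

\begin{theorem}\label{factor}
Let $\Phi$ be a $K$-invariant function supported on $X\cap K$, and let $\xi=\sum\Phi(t)[t]$, the sum running over $T(\Oo)/T(\Oo)^2$. Then $\xi$ is fixed by all $\tau_\alpha(\Oo^\times)$, and for the associated product we have
\[ S\Phi=\Delta\cdot(f\star f). \]
\end{theorem}

\begin{proof}
By Proposition \ref{cartan} we have $X\cap K=K\cdot T(\Oo)$. By Corollary \ref{triangular}(b) the element $Z\Phi$ is supported in degrees $\geq0$, and its part of degree $0$ is $\xi$. So the first claim follows from Corollary \ref{invariance} and Lemma \ref{unique}.

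By Theorem \ref{CGthm} and Proposition \ref{square}, the element $f\star f$ is $W$-invariant and lies in $\Delta^{-2}\Cb[\Lambda]$. It is also supported in degrees $\geq0$, with constant part $\xi$. Suppose that $Z\Phi-f\star f\neq0$. Its lowest degree is then non-zero, $\geq0$, and antidominant by Lemma \ref{unique}. This is impossible, since the Cartan matrix is positive definite.
\end{proof}

Write $f=\sum f_\kappa(z)u^\kappa$, where all $\kappa_\alpha\in\{0,1\}$. For unitary $z$ we have $\|f\|_z^2=\sum_\kappa|f_\kappa(z)|^2$.

\begin{corollary}\label{density}
Assume that the simple coroots are linearly independent in $Y/2Y$ and the simple roots are linearly independent in $X^*(T)/2X^*(T)$, as is the case for $\GL_n$. Let $\Phi=1_{X\cap K}$. For $h$ in the spherical Hecke algebra, with Satake transform $\widehat h$, we have
\[ \int_X(h*\Phi)\,\overline\Phi\,dx=\frac{2^r\,W(q^{-1})}{|W|}\int\widehat h(z)\,\|f\|_z^4\,|A(z)|^2\,dz . \]
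\end{corollary}

\begin{proof}
Since the $\omega_\chi$ are Hecke eigenfunctions, we have
\[ Z(h*\Phi)=\widehat h(z)\,Z\Phi=\widehat h(z)\sum_{\kappa,\kappa'}f_\kappa(z)f_{\kappa'}(z)\;u^\kappa\star u^{\kappa'} . \]
Here $\xi(t)=1$ for all $t$. The pair $(\kappa,\kappa')$ is determined by $\kappa+\kappa'$ and $\lambda$ modulo $2$. By \eqref{explicit} and the assumption, the elements $z^y(u^\kappa\star u^{\kappa'})$ with $y\in Y$ are therefore pairwise orthogonal, each of squared norm $2^r$. Now apply Theorem \ref{planch}.
\end{proof}

\subsection{The zeta function of the principal minors}

Let $G=\GL_n$, so that $\Delta=\Delta_{n-1}$. We identify $T$ with the diagonal torus of $\SL_{n+1}$ by $t\mapsto(t,\det t^{-1})$. Then $t=\prod_{i=1}^n\alpha_i^\vee(d_i(t))$, and the operators $\sigma_1,\dots,\sigma_{n-1}$ for the two groups agree. We form $\star$ for $\SL_{n+1}$, with $\xi(t)=1$ for all $t$ and with $\Pi_+=\{\alpha_n,\alpha_{n-2},\dots\}$. Write $f_m=\sum a_m(\kappa)u^\kappa$, with $f_0=1$.

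\begin{theorem}\label{minors}
Let $\mu_1,\dots,\mu_n$ be characters of $\Gamma$ with $u_i=\mu_i(\varpi)$ small. For the additive Haar measure of total mass $1$ we have
\[ \int_{\Sym_n(\Oo)}\prod_{i=1}^n\mu_i(d_i(x))\,|d_i(x)|^{-1/2}\,dx=(1-q^{-1})^n\,\Delta(u)\sum_{\kappa,\kappa'}\iota^{\langle\lambda^\sharp,\lambda\rangle/2}\,a_n(\kappa)\,a_{n-1}(\kappa')\,u^{\kappa+\kappa'}. \]
Here $\lambda=\kappa_-+\kappa'_+$ and $\lambda_0=\lambda_{n+1}=0$. The sum runs over the pairs such that, for $1\leq i\leq n$, the integer $\lambda_{i-1}+\lambda_{i+1}$ is odd if and only if $\mu_i$ is ramified.
\end{theorem}

We always have $\lambda_n=\kappa'_n=0$, so the conditions determine all $\lambda_i$ modulo $2$. If the $\mu_i$ are unramified, they say that all $\lambda_i$ are even. This gives Theorem \ref{intro3}.

\begin{proof}
Let $\Phi=|\det|^{(n+1)/4}\,1_{\Sym_n(\Oo)}$. Its restriction to each set $\{\ord\det=k\}$ has compact support in $X$, so $S\Phi$ is defined. We have
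\[ S\Phi(t)=|d_1(t)\cdots d_n(t)|^{1/2}\,\vol\{m\in U(F): m\cdot t\in\Sym_n(\Oo)\}. \]
In the coordinates $x=m\cdot t$ the additive measure is $2^{-n}(1-q^{-1})^n|d_1\cdots d_n|\,dm\,dt$. So the integral equals $2^{-n}(1-q^{-1})^n\chi(S\Phi)$ for $\chi=\prod\mu_i\circ d_i$. By \eqref{explicit} it suffices to show that
\[ H=Z\Phi-f_n\star f_{n-1} \]
vanishes. Call a formal sum \emph{flat} if its coefficient at $t=\diag(t_1,\dots,t_n)$, divided by $|t_n|^{1/2}$, is independent of $t_n\in\Oo\setminus\{0\}$. The sum $S\Phi$ is flat, because adding $c$ to $t_n$ only adds $c$ to the last diagonal entry of $m\cdot t$.

\begin{claim}
The sum $\Delta\cdot(f_n\star f_{n-1})$ is flat.
\end{claim}

\begin{proof}[Proof of the claim]
Expand $f_n=\sum\phi_\kappa(u_n)u^\kappa$ over those $\kappa$ with $\kappa_n=0$, and put $l=\kappa_{n-1}$. By Theorem \ref{CGthm} the function $(1-q^{-1}x^2)\phi_\kappa(x)$ is a polynomial. Invariance under $\rho_n$ gives $\phi_\kappa(x)=j_{-l}(x)\phi_\kappa(x^{-1})$.

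If $l$ is odd, this reads $\phi_\kappa(x)=x^{l-1}\phi_\kappa(x^{-1})$. As $\phi_\kappa$ has no poles in the unit disc, it is a polynomial of degree less than $l$. If $l$ is even, the same argument shows that $(1-q^{-1/2}x)\phi_\kappa(x)$ is a polynomial of degree at most $l$. So for $k\geq l$ the coefficient of $x^k$ in $\phi_\kappa$ is $c_\kappa q^{-k/2}$, with $c_\kappa=0$ for odd $l$.

Since $\alpha_n\in\Pi_+$, our sum is a combination of terms $\phi_\kappa(\tau_n(\varpi))\,h$, where $h=z^\beta(u^\kappa\star u^{\kappa'})$ and $z^\beta$ is a monomial of $\Delta$. The operator $\tau_n(c)$ multiplies $t_n$ by $c$. On the support of $h$ we have $\ord d_n=0$ and $\ord d_{n-1}\geq l$. So only the powers $\tau_n(\varpi)^k$ with $k\geq l$ contribute to $t_n\in\Oo$. If $l$ is odd the contribution is zero. If $l$ is even, then $h$ is fixed by $\tau_n(\Oo^\times)$, and the term is flat.
\end{proof}

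Suppose that $H\neq0$. We order degrees $\nu=(\ord t_1,\dots,\ord t_n)$ lexicographically. All $\ord d_i$ are non-negative on the support of $H$, so $H$ has a lowest degree $\nu$. The constant parts of $Z\Phi$ and $f_n\star f_{n-1}$ are both $\xi$, so $\nu\neq0$.

The coefficient of each power of $u_n$ in $f_n$ lies in $\Delta^{-1}\Cb[u]$, and $\rho_1,\dots,\rho_{n-1}$ preserve the degree in $u_n$. By Proposition \ref{square} and Corollary \ref{invariance}, the part of $H$ with a given value of $\ord\det$ therefore satisfies the hypotheses of Lemma \ref{unique} for $\GL_n$. We conclude that $0\leq\nu_1\leq\dots\leq\nu_n$, and hence $\nu_n>0$. The sum $\Delta H$ is flat and also has lowest degree $\nu$. But flatness forces it to have a non-zero term in the lower degree $(\nu_1,\dots,\nu_{n-1},0)$. This contradiction shows that $H=0$.
\end{proof}

\begin{example}
For $n=2$ and $x_i=q^{-1-s_i}$, Theorem \ref{intro3} and \eqref{f12} give
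\[ \int_{\Oo^3}|a|^{s_1}|ac-b^2|^{s_2}\,da\,db\,dc=\frac{(1-q^{-1})^2\,(1-x_1^2x_2)}{(1-x_1)(1-x_2)(1-qx_1^2x_2^2)} . \]
At $s_1=0$ this is the classical Igusa zeta function of a unimodular ternary quadratic form.
\end{example}

\end{document}
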